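\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\title{Formal loops, minimal models and torsion in orbifold cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kk}{\mathbf k}
\newcommand{\X}{\mathscr X}
\newcommand{\cC}{\mathscr C}
\newcommand{\cL}{\mathscr L}
\newcommand{\cO}{\mathscr O}
\newcommand{\fh}{\mathfrak h}
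\newcommand{\dd}{\mathsf d}
\newcommand{\ep}{\varepsilon}
\newcommand{\Horb}{H_{\mathrm{orb}}}
\newcommand{\horb}{\fh_{\mathrm{orb}}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\trdeg}{trdeg}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We deform the cycle complex of the formal loop space of an affine variety, so that it degenerates to the cycle complex of the twisted jets on either of two given compactifications.

As an application, we prove that the homological motive of a minimal model is a direct summand of the motive of any birational model, after Tate twists of its pieces. The models may have Gorenstein quotient singularities, and the coefficients may be $\QQ$ or $\FF_\ell$ with $\ell$ prime to the orders of the local groups. In particular, the total integral cohomology and the topological $K$-theory of a smooth minimal model are direct summands of those of every smooth projective variety birational to it. An example of dimension $8$ shows that the twists cannot be omitted.
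\end{abstract}

\maketitle

\section{Introduction}

Motivic integration was invented by Kontsevich \cite{Orsay} to show that birational Calabi--Yau manifolds have the same Hodge numbers. Their Betti numbers had been compared by Batyrev \cite{Bat} through $p$-adic integrals, and Wang \cite{Wang} extended that comparison to smooth minimal models. Yasuda reached quotient singularities by integrating over twisted jets. His result, obtained independently by Lupercio and Poddar \cite{LP}, is our starting point.

\begin{thm}[{\cite[Th.\ 1.5]{Y1}}]\label{yasuda}
Two $K$-equivalent complete varieties with Gorenstein quotient singularities have isomorphic rational Hodge structures on their orbifold cohomology groups. This applies in particular to two birational minimal models.
\end{thm}

For smooth projective varieties the integral cohomology groups agree as well; see McLean \cite{McL} for Calabi--Yau manifolds and Satriano--Sundbo \cite{SS} in general. In all these statements the two varieties play the same role. Wang proposed a one-sided principle behind them: a minimal model should have the smallest cohomology in its birational class. He proved it for $H^2(X,\ZZ)$ \cite[Th.\ B]{Wang}. The difficulty is that another model $X'$ need not have a morphism to the minimal model $X$. Integration then gives only an inequality of volumes, which does not bound the cohomology groups and ignores their torsion.

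We prove a one-sided theorem by algebraic correspondences, and we allow torsion coefficients. Let $\FF$ be $\QQ$ or $\FF_\ell$. Denote by $\horb(X)$ the orbifold motive of $X$ with coefficients in $\FF$, modulo homological equivalence (Definition \ref{def-motive}). Its cohomology is $\Horb^*(X,\FF)$, and it is the usual motive when $X$ is smooth. The twist $M(s)$ lowers the cohomological degrees of a motive $M$ by $2s$.

\begin{thm}[=Theorem \ref{main}]\label{main-intro}
Let $X$ and $X'$ be projective varieties with Gorenstein quotient singularities which are birational over a projective variety $S$. Suppose that $K_X$ is nef over $S$. Let $N$ be the least common multiple of the orders of the local groups of $X$ and $X'$, and let $\FF$ be $\QQ$ or $\FF_\ell$ with $\ell\nmid N$. Then there is a decomposition $\horb(X)=\bigoplus_{s\ge0}M_s$ such that $\bigoplus_{s\ge 0}M_s(s)$ is a direct summand of $\horb(X')$.
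\end{thm}

No assumption is made on $K_{X'}$, and the minimal model program is not used. The case where $S$ is a point compares a minimal model with an arbitrary model. The case $S=X$ compares an orbifold with an arbitrary projective resolution, crepant or not.

\begin{cor}\label{cor-intro}
In the situation of Theorem \ref{main-intro}, the following hold.
\begin{enumerate}
\item For every $i$, the module $\bigoplus_{j\ge0}\Horb^{i-2j}(X,\ZZ[1/N])$ is isomorphic to a direct summand of $\bigoplus_{j\ge0}\Horb^{i-2j}(X',\ZZ[1/N])$.
\item If $X$ and $X'$ are smooth, then $K^i_{\mathrm{top}}(X)$ is isomorphic to a direct summand of $K^i_{\mathrm{top}}(X')$ for $i=0,1$.
\item If $K_{X'}$ is also nef over $S$, then $\horb(X)\cong\horb(X')$.
\end{enumerate}
\end{cor}

Part (3) contains Theorem \ref{yasuda} for projective minimal models. For smooth varieties $N=1$, so (1) says that the torsion in the cohomology of a smooth minimal model appears in every smooth projective model. Part (2) is predicted by the conjecture of Bondal--Orlov \cite{BO} and Kawamata \cite{Kaw} that the derived category of a minimal model embeds in that of any other model. (For general $K$-inequalities that conjecture fails \cite{ZZ}.)

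One would like to drop the twists in Theorem \ref{main-intro} and the sums in (1). This is impossible.

\begin{thm}\label{example-intro}
There are birational smooth projective varieties $X$ and $X'$ of dimension $8$, with $K_X$ nef, such that the $2$-primary torsion subgroup of $H^8(X,\ZZ)$ has larger order than that of $H^8(X',\ZZ)$.
\end{thm}

In particular, the integral Chow motive of a smooth minimal model need not be a direct summand of the motive of a birational model.

We describe the proof of Theorem \ref{main-intro}. Let $U$ be a common affine open subset of $X$ and $X'$. Almost all twisted $\infty$-jets on either variety are formal loops on $U$, but the two spaces of jets have different specializations. We let loops acquire further poles at moving points, and record what happens when these points run into the origin. This gives one complex over a power series ring $R$, whose initial parts for two valuations of $R$ are the cycle complexes of the two spaces of jets. The nefness of $K_X$ makes a certain $R$-module finitely generated, and this lets us pass from one valuation to the other.

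Comparing two completions of an object attached to $U$ is the strategy of McLean \cite{McL}, who works with symplectic cohomology. Our deformation is an algebraic analogue of the one studied in \cite{BSV}. Loops with moving points and their factorization go back to Beilinson--Drinfeld and Kapranov--Vasserot \cite{KV}. Budur \cite{Bud} has recently built a counterpart of symplectic cohomology from formal loops.

\begin{rem}
I do not know whether Theorem \ref{main-intro} holds for Chow motives. It says nothing about the primes dividing $N$, or about $K$-equivalent varieties which are not minimal over a common base.
\end{rem}

\subsection*{Contents}
Section \ref{sec-review} reviews motives, cycle complexes and twisted jets. Section \ref{sec-main} constructs the deformed complex and proves the main theorem. Section \ref{sec-example} gives the example. Section \ref{sec-general} contains two general lemmas on loop spaces which are used in Section \ref{sec-main}.

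\subsection*{Conventions and Notations}
\begin{itemize}
\item We work over $\CC$. The varieties $X$ and $X'$ are irreducible of dimension $d$. Auxiliary varieties may be reducible.
\item Cycles and cohomology have coefficients in $\FF$ unless stated otherwise.
\item If a symbol denotes an object attached to $X$, the same symbol with a prime denotes the object attached to $X'$.
\end{itemize}

\section{Motives, cycle complexes and twisted jets; review}\label{sec-review}

\subsection{Homological motives}
For smooth projective varieties $T$ and $T_1$, let $\Alg(T,T_1)$ be the space of the maps $b_*:H^*(T)\to H^*(T_1)$ induced by cycles $b$ on $T\times T_1$. Let $\Alg^r$ be the part which raises degrees by $2r$. Adjoining Tate twists and the images of idempotents in $\Alg^0$ gives the category of \emph{homological motives}, in which $\Alg^r(M,M')=\Hom(M,M'(r))$. Its Hom spaces are finite dimensional, so the Krull--Schmidt theorem holds in it.

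\begin{lem}\label{KS}
Let $M$ and $M'$ be motives and $\KK\supset\FF$ a field. Suppose that there are $f\in\Alg(M,M')\otimes\KK$ and $g\in\Alg^{\ge0}(M',M)\otimes\KK$ with $gf=\mathrm{id}$. Then $M=\bigoplus_{s\ge0}M_s$, where $\bigoplus M_s(s)$ is a direct summand of $M'$. If the hypothesis also holds with $M$ and $M'$ exchanged, then $M\cong M'$.
\end{lem}

\begin{proof}
Fix an indecomposable motive $Q$, and let $m_r(M)$ be the multiplicity of $Q(-r)$ in $M$. Let $V_r(M)$ be the quotient of $\Hom(Q(-r),M)$ by the subspace of the maps which are not split injections. Its dimension is $m_r(M)\dim(\End Q/\mathrm{rad})$. An element of $\Alg^s$ induces maps $V_r\to V_{r+s}$. So $g$ induces a surjection $\bigoplus V_r(M')\otimes\KK\to\bigoplus V_r(M)\otimes\KK$ which does not lower $r$. Hence
\[
\sum_{r\le r_0}m_r(M)\le\sum_{r\le r_0}m_r(M')\quad\text{for every }r_0 .
\]
List the summands $Q(-r)$ of $M$ and of $M'$ by increasing $r$. The $i$-th one for $M'$ is then a twist, by some $s\ge0$, of the $i$-th one for $M$. Both assertions follow.
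\end{proof}

\subsection{Cycle complexes}
For a variety $T$, let $C(T)$ be Rost's complex \cite{Rost}, with terms
\[
C_n(T)=\bigoplus_{\xi\in T}K^M_n(\kappa(\xi))\otimes\FF .
\]
If $\xi_1$ has codimension one in the closure of $\xi$, the component of the differential $\partial$ from $\xi$ to $\xi_1$ is a sum over the discrete valuations of $\kappa(\xi)$ with center $\xi_1$. Each of them contributes its residue map followed by the norm. The other components vanish. We write $A_n(T)$ for the homology. Thus $C_0(T)$ is the group of cycles and $A_0(T)$ is the Chow group.

We use the following facts from \cite{Rost}. Proper push-forward and flat pull-back are chain maps. The cross product satisfies the Leibniz rule. A closed subvariety gives a long exact sequence. Pull-back along an affine space bundle is a quasi-isomorphism.

Let $T_1$ be smooth and projective, with tangent bundle $\pi:\mathrm{Tan}\to T_1$. The deformation of the diagonal to its normal bundle is the union of the open set $\Gm\times T_1\times T_1$ and the divisor $\mathrm{Tan}$. Let $\partial_\Delta$ be its connecting map and $\tau$ the coordinate of $\Gm$. For any variety $Z$, the composite of $b\in A(T\times T_1)$ and $\sigma\in A(T_1\times Z)$ is
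\begin{equation}\label{compose}
b\cdot\sigma=\mathrm{pr}_*(\pi^*)^{-1}\partial_\Delta(\{\tau\}\times b\times\sigma)\in A(T\times Z).
\end{equation}
If $\sigma$ is the image of the fundamental class under a proper map $(\varphi,\psi):W\to T_1\times Z$ with $\varphi$ smooth, then $b\cdot\sigma=\psi_*\varphi^*b$.

\begin{defn}
Let $Z_\infty$ be the limit of a tower of affine space bundles $Z_{n+1}\to Z_n$ between schemes of finite type. A point $\xi\in Z_\infty$ is \emph{stable} if, for large $n$, it is the generic point of the fiber over its image $\xi_n\in Z_n$. We put $C(Z_\infty)=\varinjlim C(Z_n)$.
\end{defn}

The complex $C(Z_\infty)$ is the sum of the groups $K^M_*(\kappa(\xi))\otimes\FF$ over the stable points, and its differential has the same description as above. A generization of a stable point is stable, because the heights of its images in the $Z_n$ are nondecreasing and bounded.

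\subsection{Twisted jets}
Let $X$ be projective with Gorenstein quotient singularities. Let $\X$ be the smooth Deligne--Mumford stack without reflections and with trivial generic stabilizer whose coarse space is $X$, and let $Y$ be its inertia stack. Let $Y_n$ be the stack of twisted $n$-jets, that is, of representable morphisms $[\Spec(\CC[s]/(s^{nl+1}))/\mu_l]\to\X$ with $l\ge1$. Put $t=s^l$. We recall three facts from \cite[Prop.\ 3.11, Lem.\ 3.17]{Y1} and \cite{Y2}.

\begin{enumerate}
\item[(T1)] We have $Y_0=Y$, and $Y_{n+1}\to Y_n$ is an $\A^d$-bundle. \'Etale locally, $Y_\infty$ is the space of the $\mu_l$-equivariant arcs on a chart of $\X$ with \'etale coordinates $z_i$ of weights $0\le a_i<l$. On such an arc, $z_i\in s^{a_i}\CC[[t]]$. The integer $\age=\sum a_i/l$ depends only on the component of $Y$.
\item[(T2)] Over an algebraically closed field, an arc on $X$ whose generic point lies in the smooth locus lifts to a unique twisted $\infty$-jet. The lift has no nontrivial automorphism.
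\item[(T3)] The twisted $\infty$-jets with contact order at least $a$ along a given effective Cartier divisor form a subset whose codimension tends to infinity with $a$.
\end{enumerate}

The \emph{degree} of a stable point $\xi$ of $T\times Y_\infty$ is
\[
\deg\xi=\age+\dim Y_n-\dim\overline{\{\xi_n\}}\qquad(n\gg0),
\]
where we take the component of $Y_n$ below $\xi$. If $T$ is a point, this is the age plus the codimension. We give $K_n^M(\kappa(\xi))$ the degree $\deg\xi+n$. Then $C(T\times Y_\infty)$ is the direct sum of its subcomplexes $C^r(T\times Y_\infty)$ of degree $r$, and $r\ge-\dim T$. The points of $Y_n$ with nontrivial automorphisms have codimension at least $n$. In each degree we may therefore discard them and work with schemes. We denote the homology by $A(T\times Y)$. Its part $A_0$ is the Chow group of the stack in the sense of \cite{EG}.

The next lemma is a variant of a construction of Kresch and Vistoli \cite{KrV}. When $X$ is smooth, one can take $P=X$.

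\begin{lem}
Suppose that the orders of the local groups of $X$ divide an integer $N$ which is invertible in $\FF$. Then there is a smooth projective variety $P$ and a morphism $p:P\to Y$ which, over each component of $Y$, is generically finite of degree invertible in $\FF$.
\end{lem}

\begin{proof}
Work over one component and take $m>\dim Y$. In the projective bundle of $(\cO\oplus T_\X)^{\oplus m}$ over $Y$, the points with nontrivial automorphisms have codimension at least $m$. The line bundle $\cO(N)$ descends to the coarse space. It becomes very ample there after a twist from the base and passage to a power whose exponent is invertible in $\FF$. Intersect as many general members as the dimension of the fibers. The result is smooth, avoids the points with automorphisms, and has invertible degree.
\end{proof}

Let $p^\dagger$ be the pull-back $p^*$ divided by the degree. By the projection formula, $p_*p^\dagger=\mathrm{id}$ on $H^*(Y)$, and on $A(T\times Y)$ for smooth projective $T$. In particular $A_0(T\times Y)$ and $A_1(T\times Y)$ vanish in large degrees. Let $\delta$ be the cycle on $P\times Y_\infty$ which is the image of the fundamental class of $P\times_YY_\infty$. Then
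\begin{equation}\label{delta}
b\cdot\delta=p_*b\qquad\text{for }b\in A(T\times P),
\end{equation}
and the degree of $\delta$ over each component of $Y$ is the age.

\begin{defn}\label{def-motive}
The algebraic idempotent $p^\dagger p_*$ of $H^*(P)$ defines a motive for each component of $Y$. Twist it by $-\age$. The \emph{orbifold motive} $\horb(X)$ is the sum of these motives.
\end{defn}

Its cohomology is $\Horb^i(X)=\bigoplus H^{i-2\age}(Y)$, and the same formula defines $\Horb^i(X,\ZZ[1/N])$. The shift in \cite{Y1} is the age of the inverse component, which gives an isomorphic sum. A class $\phi\in A_0(T\times Y)$ of degree $r$ induces an element $\phi_*\in\Alg^r(T,\horb(X))$, and every element arises in this way. This space is zero for $r>d$.

\section{Loops with moving points}\label{sec-main}

In this section, $X$, $X'$, $S$, $N$ and $\FF$ are as in Theorem \ref{main-intro}. We write $\fh=\horb(X)$ and $\fh'=\horb(X')$.

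\subsection{Loops on a common open subset}
Let $H$ be the pull-back of a general very ample divisor on $S$. Choose a smooth common open subset $U$ of $X$ and $X'$, disjoint from $H$, together with
\begin{itemize}
\item an \'etale morphism $u=(u_1,\dots,u_d):U\to\A^d$,
\item effective very ample divisors $L$ and $L'$ with supports $X\setminus U$ and $X'\setminus U$, each equal to $N$ times a Cartier divisor.
\end{itemize}
To find them, start from any such open set with \'etale coordinates. Shrink it to the complement of an ample divisor $L_0$ on $X$, and then to the complement of an ample divisor on $X'$. Since $X$ is $\QQ$-factorial, we may add the new boundary components to a large multiple of $L_0$.

Let $K$ and $K'$ be the divisors of $du_1\wedge\dots\wedge du_d$ on $X$ and $X'$. A loop $\gamma\in U(\kappa((t)))$ extends to an arc on $X$. So it has a contact order $\ord_\gamma G$ along every divisor $G$ supported on $X\setminus U$, and likewise for $X'$. Since $X$ is canonical and $K$ is nef over $S$, the negativity lemma \cite[Lem.\ 3.39]{KM} on a common resolution gives $\ord_\gamma K\le\ord_\gamma K'$.

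Let $D$ be a variety and $q\in\cO(D)[t]$ a monic polynomial. For a ring $B$ over $D$, put $B[[q]]=\varprojlim B[t]/(q^n)$ and $B((q))=B[[q]][1/q]$. Let $\cL(q)\to D$ be the ind-scheme with points $U(B((q)))$, and let $\cL=\cL(t)$ be the usual loop space. By Lemma \ref{tower}, $\cL(q)$ is an increasing union of limits of towers of affine space bundles. So $T\times\cL(q)$ has stable points and a complex $C(T\times\cL(q))$. Each stable point has a normalized dimension $\dim\xi\in\ZZ$ (Definition \ref{def-dim}). If $q_1$ and $q_2$ are coprime at every point of $D$, we have the \emph{factorization}
\[
\cL(q_1q_2)=\cL(q_1)\times_D\cL(q_2),
\]
which is compatible with stable points and dimensions.

By Lemma \ref{compare}, the spaces $T\times\cL$, $T\times Y_\infty$ and $T\times Y'_\infty$ have the same stable points, with the same residue fields, and
\begin{equation}\label{degree}
\deg\xi=-\dim\xi-\ord_\xi K\ \ge\ \deg'\xi=-\dim\xi-\ord_\xi K' .
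\end{equation}
Thus the three complexes have the same terms. Their differentials are different.

\subsection{The deformed complex}
For a prime divisor $E\subset X\setminus U$, the generic untwisted arc centered on $E$ is a stable point of $\cL$. Let $\zeta_j$, $j\in J$, be the distinct points obtained in this way from $X$ and from $X'$. Let $J_X\subset J$ index those which come from divisors $E_j\subset X$. The degree of a stable point of $\cL$ is a nonnegative integer, and only the generic untwisted arc has degree $0$. Hence
\begin{equation}\label{zeta}
\deg\zeta_j\ge1\quad(j\in J),\qquad\deg\zeta_j=1\quad(j\in J_X).
\end{equation}

For $k\in\ZZ_{\ge0}^J$, let $D_k\cong\A^{|k|}$ be the space of the tuples $(q_j)$ of monic polynomials of degrees $k_j$. Put $\cL_k=\cL(t\prod q_j)$. Its fiber over the origin $(t^{k_j})$ is $\cL$.

Over the open set where $t\prod q_j$ has distinct roots, pass to the Galois cover $\tilde D$ which orders the roots of each $q_j$. There $T\times\cL_k$ becomes $\tilde D\times(T\times\cL)\times\cL^{|k|}$. For a stable point $\xi$ of $T\times\cL$, the generic point of
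\[
\tilde D\times\overline{\{\xi\}}\times\prod_j\overline{\{\zeta_j\}}^{\,k_j}
\]
is Galois invariant. It descends to a stable point $\xi^{(k)}$ of $T\times\cL_k$, with $\kappa(\xi)\subset\kappa(\xi^{(k)})$ and
\begin{equation}\label{dimk}
\dim\xi^{(k)}=\dim\xi+\sum_jk_j(1+\dim\zeta_j).
\end{equation}
The inclusions of fields define a linear map $a\mapsto a^{(k)}$ from $C(T\times\cL)$ to $C(T\times\cL_k)$.

\begin{defn}
Let $\dd_ka\in C(T\times\cL)$ be the part of $\partial(a^{(k)})$ which lies over the origin of $D_k$. With variables $x=(x_j)_{j\in J}$, put $\dd=\sum_kx^k\dd_k$.
\end{defn}

\begin{prop}
We have $\dd^2=0$.
\end{prop}

\begin{proof}
For $k=i+m$, multiplication by $(t^{i_j})$ embeds $D_m$ in $D_k$, and $\cL_k$ restricts to $\cL_m$. We claim that, with these identifications,
\begin{equation}\label{boundary}
\partial(a^{(k)})=\sum_{i+m=k}(\dd_ia)^{(m)} .
\end{equation}
Compare the two sides over the locus where each $q_j$ vanishes to order exactly $i_j$ at $t=0$. Let $W\subset D_i\times D_m$ be the open set of the pairs $((q_{1j}),(q_{2j}))$ such that $t\prod q_{1j}$ and $\prod q_{2j}$ are coprime. Multiplication $W\to D_k$ is \'etale, and it maps the part of $W$ over the origin of $D_i$ isomorphically onto our locus. By factorization, the pull-back of $\cL_k$ to $W$ is open in $\cL_i\times\cL(\prod q_{2j})$. The pull-back of $a^{(k)}$ is the cross product of $a^{(i)}$ with a cycle on the second factor, namely the one formed by $m_j$ moving copies of each $\zeta_j$. A cycle is killed by $\partial$, so the Leibniz rule gives \eqref{boundary} over our locus.

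Now apply $\partial$ to \eqref{boundary} and take the part over the origin. This gives $\sum_{i+m=k}\dd_m\dd_ia=0$.
\end{proof}

\subsection{Curve classes and weights}
The component of $\dd_k$ from $\xi$ to $\xi_1$ is a sum over valuations of $\kappa(\xi^{(k)})$. We call them \emph{branches}. Let $O$ be the completed valuation ring of a branch. The polynomials $q_j\in O[t]$ are distinguished, so $O[[q]]=O[[t]]$ for $q=t\prod q_j$. The branch therefore gives a rational map
\[
\gamma:\Sigma=\Spec O[[t]]\dashrightarrow X
\]
which sends the complement of $\{q=0\}$ into $U$.

\begin{lem}\label{curve}
For each branch there is an effective $1$-cycle $\beta$ on $X$, defined over the residue field of $O$, such that
\begin{equation}\label{beta}
G\cdot\beta=\ord_\xi G+\sum_jk_j\ord_{\zeta_j}G-\ord_{\xi_1}G
\end{equation}
for every divisor $G$ supported on $X\setminus U$. We have $\beta=0$ if and only if $\gamma$ is a morphism. Moreover
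\begin{equation}\label{degchange}
\deg\xi_1=\deg\xi+1+K\cdot\beta+\sum_jk_j(\deg\zeta_j-1).
\end{equation}
The same holds for $X'$.
\end{lem}

\begin{proof}
Resolve $\gamma$ by blowing up closed points, obtaining $\tilde\gamma:\tilde\Sigma\to X$. Let $C\subset\Sigma$ be the fiber over the closed point of $\Spec O$. Its total transform is $\tilde C+Z$, where $\tilde C$ is the strict transform and $Z$ is effective and contains every exceptional curve. Put $\beta=\tilde\gamma_*Z$. It vanishes exactly when all exceptional curves are contracted, that is, when $\gamma$ is a morphism.

The push-forward of $\tilde\gamma^*G$ to $\Sigma$ is $(\ord_\xi G)\{t=0\}+\sum(\ord_{\zeta_j}G)\{q_j=0\}$. By the projection formula, $\tilde\gamma^*G\cdot(\tilde C+Z)=\ord_\xi G+\sum k_j\ord_{\zeta_j}G$. Since $\tilde\gamma^*G\cdot\tilde C=\ord_{\xi_1}G$, we get \eqref{beta}. Finally $\dim\xi_1=\dim\xi^{(k)}-1$, so \eqref{degchange} follows from \eqref{degree}, \eqref{dimk} and \eqref{beta}.
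\end{proof}

By \eqref{beta}, the number $H\cdot\beta\ge0$ depends only on $(\xi,k,\xi_1)$. It is the same for $X$ and $X'$, and it is additive when components of $\dd$ are composed. \emph{From now on we delete from $\dd$ the components with $H\cdot\beta>0$.} We still have $\dd^2=0$. Every remaining branch has $K\cdot\beta\ge0$, because $K$ is nef over $S$.

Put $e_j=\ord_{\zeta_j}L$ for $j\in J_X$, and $e_j=\ord_{\zeta_j}L+N$ otherwise. These are positive multiples of $N$. A \emph{term} is an expression $x^ka$, where $k\in(\frac1N\ZZ_{\ge0})^J$ and $a\in K_n^M(\kappa(\xi))\otimes\FF$ for one stable point $\xi$. Its degree is $\deg\xi+n$, and its two \emph{weights} are
\[
w=\sum_je_jk_j-\ord_\xi L,\qquad w'=\sum_je'_jk_j-\ord_\xi L' .
\]
By \eqref{zeta} and \eqref{degchange}, $\dd$ does not lower the degree. Since $NE_j$ is Cartier, we can form the term
\[
\langle a\rangle=\prod_{j\in J_X}x_j^{\ord_\xi E_j}\cdot a ,
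\]
which has $w=0$. We extend $\langle\ \rangle$ linearly.

\begin{prop}\label{initial}
The operator $\dd$ does not lower $w$. The part of $\dd\langle a\rangle$ with $w=0$ is $\langle\partial a\rangle$, where $\partial$ is the differential of $C(T\times Y_\infty)$. The same holds for $X'$.
\end{prop}

\begin{proof}
By \eqref{beta}, a branch raises $w$ by $L\cdot\beta+N\sum_{j\notin J_X}k_j$. So it preserves $w$ exactly when $\gamma$ is a morphism and $k$ is supported on $J_X$. Such a branch has not been deleted, and it satisfies $k_j=\ord_{\xi_1}E_j-\ord_\xi E_j$. It remains to match these branches with the valuations which define $\partial$, in such a way that the completions agree.

Let $v$ be a valuation of $\kappa(\xi)$ which contributes to $\partial$, with center $\xi_1\in T\times Y_\infty$ and completed ring $O$. Thus $\deg\xi_1=\deg\xi+1$. We have a twisted $\infty$-jet over $O$, hence a morphism $\gamma:\Sigma\to X$ which lifts to $\X$ away from $t=0$. The part of $\gamma^*E_j$ away from $t=0$ is defined by a distinguished polynomial $q_j$. These polynomials and $\gamma$ give an $O$-point of some $T\times\cL_k$, with closed point $\xi_1$. Its generic point $\eta$ is a proper generization of $\xi_1$. So $\eta$ is stable and $\dim\eta\ge\dim\xi_1+1$.

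After a finite extension, let $t_1,\dots,t_r$ be the distinct roots of $\prod q_j$, and let $\omega_i\in\cL$ be the expansion of $\gamma$ at $t_i$. It is a stable point given by an untwisted arc centered on $X\setminus U$. Hence $\deg\omega_i\ge1$, with equality only if $\omega_i=\zeta_j$ for some $j\in J_X$. As $\gamma$ is a morphism, $\ord_{\xi_1}K=\ord_\xi K+\sum\ord_{\omega_i}K$. Factorization and \eqref{degree} now give
\[
\dim\eta\le\dim\xi+\sum_i(1+\dim\omega_i)=\dim\xi_1+1+\sum_i(1-\deg\omega_i).
\]
So all these inequalities are equalities. This means that each $\omega_i$ is some $\zeta_j$, that the roots are simple, and that $\xi$, the $t_i$ and the $\omega_i$ are independent. Thus $\eta=\xi^{(k)}$. Since $\kappa(\xi)\subset\kappa(\xi^{(k)})\subset\mathrm{Frac}\,O$, we have found a branch which preserves $w$ and has the same completion as $v$.

Conversely, take a branch which preserves $w$, with completed ring $O_1$. Away from $t=0$, the morphism $\gamma$ takes values in $U$ and in the generic points of the $E_j$, so it lifts uniquely to $\X$. By (T2) the lift extends over the generic point of $t=0$ after we adjoin $s=t^{1/l}$, where $l$ is the order of the twisted jet $\xi$. The purity lemma \cite[Lem.\ 2.4.1]{AV} says that, for a morphism from a regular two-dimensional local scheme to $X$, a lift to $\X$ over the punctured spectrum extends uniquely. By uniqueness the extension $\Spec O_1[[s]]\to\X$ is $\mu_l$-equivariant. The induced morphism from the quotient stack is representable, because the order of an automorphism is locally constant.

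We thus have an $O_1$-point of $T\times Y_\infty$ with generic point $\xi$ and closed point $\xi_1$. By \eqref{degchange}, $\deg\xi_1=\deg\xi+1$. So the branch restricts to a valuation $v$ of $\kappa(\xi)$ of the kind considered above. By the uniqueness of distinguished polynomials, our $O_1$-point of $T\times\cL_k$ is the base change of the one constructed from $v$. The two constructions are therefore mutually inverse.

The nefness of $K$ was not used, so the argument applies to $X'$.
\end{proof}

\subsection{Correspondences}
Put $R=\FF[[x_j^{1/N}:j\in J]]$.

\begin{defn}
Let $\cC(T)$ be the $R$-module of the formal sums $\sum_kx^ka_k$, with $a_k\in C(T\times\cL)$, on whose terms $w$ and $w'$ are bounded below. It is a complex with differential $\dd$.
\end{defn}

For a closed subvariety $T_0\subset T$, the complex $\cC(T_0)$ is a subcomplex of $\cC(T)$ with quotient $\cC(T\setminus T_0)$. So there are connecting maps. Proper push-forward in $T$ and pull-back along a vector bundle over $T$ commute with $a\mapsto a^{(k)}$, with $\partial$, and with taking the part over the origin. Hence they commute with $\dd$. In the same way,
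\[
\dd(b\times\sigma)=\partial b\times\sigma\pm b\times\dd\sigma\qquad\text{for }b\in C(T_1),\ \sigma\in\cC(T).
\]
The last three operations change neither $k$ nor the image of a point in $\cL$, so they preserve the weights.

For $\alpha=(a,a')\in\ZZ_{\ge0}^2$, let $\cL_\alpha$ be the set of the loops with $\ord L=a$ and $\ord L'=a'$. The number $\ord_\gamma L$ is the largest order of a pole of $\gamma^*f$ for $f\in H^0(X,\cO(L))\subset\cO(U)$, and similarly for $L'$. By Lemma \ref{tower}, $\cL_\alpha$ is therefore locally closed and of the form $Z_\alpha\times\A^\infty$, with $Z_\alpha$ a quasi-affine variety.

Suppose that the terms of $\sigma$ satisfy $w\ge-a$ and $w'\ge-a'$. The \emph{$\alpha$-part} of $\sigma$ is the sum of its terms which have $k=0$ and lie on $T\times\cL_\alpha$. Taking the $\alpha$-part is a chain map to $C(T\times\cL_\alpha)$, and it commutes with the operations above.

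\begin{lem}\label{approx}
Suppose that for every $\alpha$ and every cycle $c$ on $T\times\cL_\alpha$ we are given $\theta(c)\in\cC_0(T)$, with $w\ge-a$ and $w'\ge-a'$, whose $\alpha$-part is rationally equivalent to $c$. Then every $\sigma\in\cC_0(T)$ can be written as
\[
\sigma=\sum_{k,\alpha}x^k\theta(c_{k,\alpha})+\dd\rho ,
\]
with finitely many $\alpha$ for each $k$. The summands and $\rho$ can be chosen to satisfy the same lower bounds on $w$ and $w'$ as $\sigma$.
\end{lem}

\begin{proof}
The bounds on the weights allow only finitely many $\alpha$ for each $k$. Run through the allowed pairs $(k,\alpha)$ by increasing $|k|$, and for fixed $k$ by decreasing $a+a'$. Let $x^kc$ be the part of the current remainder at $(k,\alpha)$. Choose $\rho_0\in C_1(T\times\cL_\alpha)$ such that $\theta(c)+\dd\rho_0$ has $\alpha$-part $c$, and subtract $x^k(\theta(c)+\dd\rho_0)$. This respects the bounds, clears $(k,\alpha)$, and otherwise changes only later pairs.
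\end{proof}

Apply the lemma to the total space of a vector bundle. By homotopy invariance on each $\cL_\alpha$, every element of $\cC_0$ is then a pull-back plus a boundary, with the same bounds on the weights. So if $T_1$ is smooth and projective, $b$ is a cycle on $T\times T_1$ and $\sigma\in\cC_0(T_1)$, formula \eqref{compose} produces an element
\[
b\cdot\sigma\in\cC_0(T).
\]
It depends on choices, which will not matter. It satisfies the same lower bounds on $w$ and $w'$ as $\sigma$. Up to rational equivalence, its $\alpha$-part is the composite of $b$ with the $\alpha$-part of $\sigma$.

\subsection{Reduction to the minimal model}
Put $\kk=\FF(y_j:j\in J)$ and $\Lambda=\kk((\ep))$. Embed $R$ in $\kk[[\ep]]$ by $x_j^{1/N}\mapsto y_j\ep^{e_j/N}$. Using the $e'_j$ gives a second embedding $R\subset\Lambda'$.

A term $x^ka$ of weight $w$ becomes $\ep^w\langle a\rangle$ times a Laurent monomial in the $y_j$. By (T3), $\ord L$ is bounded on the stable points of $T\times\cL$ of bounded degree. So only finitely many $k$ occur in terms of given weight $w$ and given degree. Identifying $\langle a\rangle$ with $a$, we can therefore expand every $\sigma\in\cC(T)$ with $w\ge0$ in
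\[
\cC_X(T)=\Bigl(\prod_rC^r(T\times Y_\infty)\otimes\kk\Bigr)[[\ep]] .
\]
Let $\ini(\sigma)$ be its constant term. By Proposition \ref{initial}, $\ini$ is a chain map. It commutes with our operations, so
\begin{equation}\label{in}
\ini(b\cdot\sigma)=b\cdot\ini(\sigma)\quad\text{up to rational equivalence.}
\end{equation}
All this holds for $X'$ too. What is special to $X$ is that $\dd$ does not lower the degree. It therefore extends to $\cC_X(T)$, and it preserves the subspace $F^r$ of the elements of degree at least $r$.

\begin{prop}\label{Phi}
For smooth projective $T$ there are $R$-linear maps $\Phi:\cC_0(T)\to\Alg(T,\fh)\otimes\Lambda$ with the following properties.
\begin{enumerate}
\item $\Phi(\dd\rho)=0$.
\item $\Phi(b\cdot\sigma)=\Phi(\sigma)\,b_*$.
\item If all terms of $\sigma$ have $w\ge m$ and degree at least $r$, then $\Phi(\sigma)\in\Alg^{\ge r}(T,\fh)\otimes\ep^m\kk[[\ep]]$. In particular $\Phi(\sigma)=0$ if $r>d$.
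\item $\Phi(\langle\delta\rangle)\equiv p_*$ modulo $\ep$.
\end{enumerate}
\end{prop}

\begin{proof}
The complex $\cC_X(T)$ is $\ep$-adically complete and has no $\ep$-torsion, and its differential modulo $\ep$ is $\partial$. Pull-back along a vector bundle is a quasi-isomorphism modulo $\ep$, hence a quasi-isomorphism. The same holds for each $F^r$. So \eqref{compose} makes sense on homology, and for every variety $T$ we obtain a map
\[
\Psi:A_n(T\times P)\otimes\kk\to H_n(\cC_X(T)),\qquad b\mapsto b\cdot\langle\delta\rangle .
\]

We claim that $\Psi$ commutes, up to the usual signs, with push-forward, pull-back, cross products and connecting maps in the variable $T$. Indeed, $b\mapsto b\times\langle\delta\rangle$ is a chain map which commutes with them, and the remaining steps of \eqref{compose} act on other factors. Push-forwards, pull-backs and cross products on different factors commute already on chains. They are chain maps compatible with supports, so they commute with connecting maps. Finally, the connecting maps of closed subsets of two different factors anticommute, as in any $3\times3$ diagram of short exact sequences of complexes. This proves the claim. The signs cancel in the operator $\partial_\Delta(\{\tau\}\times\,\cdot\,)$, which is even. Hence
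\begin{equation}\label{assoc}
\Psi(b\cdot b_1)=b\cdot\Psi(b_1)
\end{equation}
for cycles $b$ on $T\times T_1$ and $b_1$ on $T_1\times P$.

Now let $T$ be smooth and projective. By \eqref{delta}, the reduction of $\Psi$ modulo $\ep$ is $p_*$, which is surjective. So $H_1(\cC_X(T))\to H_1(\cC_X(T)/\ep)$ is surjective, and $\ep$ acts injectively on $H_0(\cC_X(T))$. It follows that every class $\sigma\in H_0(\cC_X(T))$ has a unique expansion
\[
\sigma=\sum_{n\ge0}\ep^n\,\Psi(p^\dagger\phi_n),\qquad\phi_n\in A_0(T\times Y)\otimes\kk .
\]
Existence follows by successive approximation on chains. For uniqueness, divide a vanishing expansion by its lowest power of $\ep$ and reduce modulo $\ep$.

Put $\Phi(\sigma)=\sum\ep^n(\phi_n)_*$, and extend $\Phi$ to $\cC_0(T)$ by inverting $\ep$. Properties (1) and (4) are clear. Property (2) follows from \eqref{assoc} and $b\cdot p^\dagger\phi=p^\dagger(b\cdot\phi)$. For (3), carry out the approximation inside $F^r$.
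\end{proof}

The map $\Phi$ commutes with $x$-adically convergent sums whose terms have a common lower bound on $w$. Indeed, by (3) we may discard the terms of degree greater than $d$, and on the remaining terms $w$ tends to infinity with $|k|$.

\subsection{Main theorem}
Let $\KK$ be the fraction field of $R$. It is a subfield of both $\Lambda$ and $\Lambda'$.

\begin{thm}\label{main}
There are $f\in\Alg(\fh,\fh')\otimes\KK$ and $g\in\Alg^{\ge0}(\fh',\fh)\otimes\KK$ with $gf=\mathrm{id}$. Consequently $\fh=\bigoplus_{s\ge0}M_s$, where $\bigoplus M_s(s)$ is a direct summand of $\fh'$.
\end{thm}

We first deduce the corollary stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor-intro}]
Part (3) follows from Lemma \ref{KS}. For the other parts, fix a prime $\ell\nmid N$, take $\FF=\FF_\ell$, and let $E$ be $H\ZZ$ or $MU$. For smooth projective $T$ and $T_1$, consider the $\ZZ_\ell$-span in $E^*(T\times T_1)\otimes\ZZ_\ell$ of the classes of morphisms from smooth projective varieties. These spans are closed under composition, being the images of algebraic cobordism \cite{LM}. They define a category of motives whose Hom groups are finite $\ZZ_\ell$-modules. It has a functor to homological motives over $\FF_\ell$, which is full by resolution of singularities.

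This functor reflects automorphisms. Indeed, an endomorphism of the motive of $T$ is an endomorphism of the $\ell$-completed function spectrum $E^T$, which is a finite module over the $\ell$-completion of $E$. If it is invertible on $H^*(T,\FF_\ell)$, it is invertible by Nakayama's lemma. Its inverse is a polynomial in it, since the endomorphism ring is finite over $\ZZ_\ell$. Also, idempotents lift along surjections of finite $\ZZ_\ell$-algebras. So the decomposition of $\fh$ lifts, and so does the split injection $\bigoplus M_s(s)\to\fh'$.

Taking $E=H\ZZ$ and applying cohomology gives (1) after tensoring with $\ZZ_\ell$, because every $s$ is nonnegative. Taking $E=MU$ and applying $K$-theory, which is not affected by twists, gives (2) after tensoring with $\ZZ_\ell$. As $\ell$ is arbitrary, the structure theorem for finitely generated modules completes the proof.
\end{proof}

For smooth projective $T$, put $M(T)=\Phi(\cC_0(T))\subset\Alg(T,\fh)\otimes\Lambda$.

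\begin{lem}\label{finite}
The $R$-module $M(T)$ is finitely generated. For $\sigma=\sum x^ka_k\in\cC_0(T)$, we have $\Phi(\sigma)=\sum x^k\Phi(a_k)$ in the $x$-adic topology of $M(T)$.
\end{lem}

\begin{proof}
Compactify $Z_\alpha$ projectively. By resolution of singularities and noetherian induction, there is a finite disjoint union $T_\alpha$ of projective resolutions of subvarieties of the compactification, such that every point of $Z_\alpha$ has a preimage with the same residue field. Let $\Gamma_\alpha$ be the cycle on $T_\alpha\times\cL_\alpha$ given by the graph. Every cycle on $T\times Z_\alpha$ is the restriction of the push-forward of a cycle $b$ on $T\times T_\alpha$. So Lemma \ref{approx} applies with elements $\theta(c)=b\cdot\Gamma_\alpha$. By Proposition \ref{Phi} and the continuity of $\Phi$,
\[
\Phi(\sigma)=\sum_\alpha\Phi(\Gamma_\alpha)\sum_kx^k(b_{k,\alpha})_* .
\]
The inner sum lies in the finitely generated module $\Alg(T,T_\alpha)\otimes R$.

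Each component of $\Gamma_\alpha$ has the same degree as its image in $\cL_\alpha$. By (T3) for $X$ and $X'$ and by \eqref{degree}, only finitely many $\cL_\alpha$ contain stable points of degree at most $d$. So $\Phi(\Gamma_\alpha)=0$ for all but finitely many $\alpha$. Since $R$ is noetherian, $M(T)$ is finitely generated.

In particular $M(T)$ is complete, and $\sum x^k\Phi(a_k)$ converges in it. Its inclusion in $\Alg(T,\fh)\otimes\Lambda$ is continuous, so the limit is $\Phi(\sigma)$.
\end{proof}

The cycles $\delta$ and $\delta'$ give two elements
\[
\lambda=\Phi(\langle\delta\rangle)\,p^\dagger\in\Alg(\fh,\fh)\otimes\Lambda,\qquad
\lambda'=\Phi(\langle\delta'\rangle')\,p'^\dagger\in\Alg(\fh',\fh)\otimes\Lambda .
\]
Note that both are defined with the map $\Phi$ of $X$.

\begin{lem}\label{generate}
For every smooth projective $T$,
\[
M(T)\otimes_R\KK=\lambda\,\bigl(\Alg(T,\fh)\otimes\KK\bigr)=\lambda'\,\bigl(\Alg(T,\fh')\otimes\KK\bigr).
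\]
\end{lem}

\begin{proof}
We treat $\lambda'$. The proof for $\lambda$ is the same without the primes. Let $\phi\in A_0(T\times Y')$, and let $b$ be a cycle representing $p'^\dagger\phi$. Then $\lambda'\phi_*=\Phi(b\cdot\langle\delta'\rangle')$ lies in $M(T)$. So $\lambda'$ defines a $\KK$-linear map $\Alg(T,\fh')\otimes\KK\to M(T)\otimes_R\KK$. We may check its surjectivity after extending scalars to $\Lambda'$.

In $M(T)\otimes_R\Lambda'$, let $V$ be the $\kk[[\ep]]$-span of the elements $\Phi(\langle c\rangle')\otimes1$, where $c$ runs over the cycles on $T\times\cL$. By Lemma \ref{finite}, $V$ is finitely generated and spans the whole space. Let $\chi(c)$ be the class of $\Phi(\langle c\rangle')\otimes1$ in $V/\ep V$, and extend $\chi$ linearly over $\kk$.

Let $\sigma\in\cC_0(T)$ have $w'\ge0$. A term of weight $w'$ contributes an element of $\ep^{w'}V$, and the series in Lemma \ref{finite} converges in $M(T)\otimes_R\Lambda'$. Hence $\Phi(\sigma)\otimes1$ lies in $V$, and its class in $V/\ep V$ is $\chi(\ini'(\sigma))$, a sum with finitely many nonzero terms.

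Apply this to $\sigma=\dd\langle\rho\rangle'$ with $\rho\in C_1(T\times\cL)$. By Propositions \ref{initial} and \ref{Phi}(1), $\chi$ factors through $A_0(T\times Y')\otimes\kk$. Next apply it to $\sigma=b\cdot\langle\delta'\rangle'$. By \eqref{in} and \eqref{delta}, the class of $\lambda'\phi_*$ in $V/\ep V$ is $\chi(\phi)$. So the elements $\lambda'\phi_*$ span $V/\ep V$. By Nakayama's lemma they span $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{generate} to $\Phi(\langle\delta'\rangle')\in M(P')$ and to $\Phi(\langle\delta\rangle)\in M(P)$. We obtain
\[
\lambda'=\lambda g,\qquad\lambda=\lambda'f
\]
with $g\in\Alg(\fh',\fh)\otimes\KK$ and $f\in\Alg(\fh,\fh')\otimes\KK$. By Proposition \ref{Phi}(4), $\lambda\equiv\mathrm{id}$ modulo $\ep$. So $\lambda$ is invertible, and $gf=\mathrm{id}$.

Over each component of $Y$, the degree of $\delta$ is the age. Over each component of $Y'$, we have $\deg\delta'\ge\deg'\delta'=\age$ by \eqref{degree}. By Proposition \ref{Phi}(3), neither $\lambda$ nor $\lambda'$ lowers the degree in orbifold cohomology. The same is then true of $g=\lambda^{-1}\lambda'$. The last assertion follows from Lemma \ref{KS}.
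\end{proof}

\section{An example}\label{sec-example}

In this section we prove Theorem \ref{example-intro}. The notation is independent of the preceding section.

\subsection{Two toric sixfolds with an involution}
Let $\Gm^3$ act on $\A^9$, with coordinates $x,x',h\in\A^2$ and $y,y',z\in\A^1$, by the following weights:
\[
\begin{array}{cccccc}
x&x'&h&y&y'&z\\ \hline
(1,0,0)&(0,1,0)&(0,0,1)&(-1,0,-1)&(0,-1,-1)&(-1,-1,-1)
\end{array}
\]
The ring of invariants is generated by the $16$ entries of the tensors $xyh$, $x'y'h$ and $xx'zh$. Let $W$ and $W'$ be the GIT quotients for the characters $(1,1,1)$ and $(-2,-2,-3)$. They are birational and projective over $\A^{16}$.

The first semistable locus is $\{xx'h\ne0\}$. So $W$ is the total space of
\[
\cO(-1,0,-1)\oplus\cO(0,-1,-1)\oplus\cO(-1,-1,-1)
\]
over $\PP^1\times\PP^1\times\PP^1$, and $K_W$ is the pull-back of $\cO(0,0,1)$.

For the second character, the exponents $(b,b',c)$ of $(y,y',z)$ range over the polyhedron
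\[
b,b',c\ge0,\quad b+c\ge2,\quad b'+c\ge2,\quad b+b'+c\ge3 .
\]
Its vertices are $(2,2,0)$, $(1,1,1)$, $(1,0,2)$, $(0,1,2)$ and $(0,0,3)$. So a point is semistable if and only if one of
\[
yy'h,\quad yy'z,\quad xyz,\quad x'y'z,\quad xx'z
\]
is nonzero. In each case the three weights form a basis of $\ZZ^3$, so $W'$ is smooth.

Let $\iota$ be the involution exchanging $(x,y)$ and $(x',y')$, and let $\Gm$ scale $(y,y',z)$. The group $\langle\iota\rangle\times\Gm$ acts compatibly on $W$, $W'$ and $\A^{16}$, and $\Gm$ acts on $\A^{16}$ by scalars.

Let $F\subset W$ and $F'\subset W'$ be the fibers over $0\in\A^{16}$. From the semistable loci we read off the following.
\begin{itemize}
\item $F=(\PP^1\times\PP^1)\times\PP^1$, and $\iota$ exchanges the first two factors.
\item $F'\cap\{h=0\}=\PP^2\times\PP^2$, with coordinates $(x:y')$ and $(x':y)$, and $\iota$ exchanges the factors. The rest of $F'$ is $\{x=x'=0,\ yy'h\ne0\}$. It is a line bundle over $\PP^1$ on which $\iota$ acts trivially.
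\item The complements of the common open set $W\cap W'$ are $F\sqcup Z\sqcup\iota Z$ in $W$ and $F'\sqcup Z'\sqcup\iota Z'$ in $W'$, where
\[
Z=\{xyh\ne0,\ y'=z=0\},\qquad Z'=\{xyh\ne0,\ x'=0\}.
\]
Both are $\PP^1$-bundles over the variety of the $2\times2$ matrices $xyh$ of rank one. Their fiber coordinates are $x'$ and $(y':z)$, and both have $\Gm$-equivariant sections.
\end{itemize}
In particular $H^6(F,\ZZ)$ is the trivial module $\ZZ$, while $H^6(F',\ZZ)$ is the regular representation of $\langle\iota\rangle$. The first is not a direct summand of the second. We turn this into torsion by twisting with a double cover.

\subsection{Proof of Theorem \ref{example-intro}}
Let $Q$ be the product of an Enriques surface and $\PP^{16}$, and let $\eta$ be the line bundle of order two defining its universal cover. Choose a line bundle $L$ such that $L$ and $L\otimes\eta$ are very ample and $K_Q+13L$ is nef. The cover and $L$ define a torsor under $\langle\iota\rangle\times\Gm$. Let $\mathscr W$, $\mathscr W'$ and $\mathscr V$ be the associated bundles over $Q$ with fibers $W$, $W'$ and $\A^{16}$. The vector bundle $\mathscr V$ is a sum of copies of $L$ and $L\otimes\eta$.

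Let $\sigma$ be a general section of $\mathscr V$. Let $X\subset\mathscr W$ and $X'\subset\mathscr W'$ be the preimages of $\sigma(Q)$. They are projective. Since $\mathscr V$ is globally generated, Bertini's theorem shows that they are smooth of pure dimension $18+6-16=8$, and that their common open subset is dense in both. So their connected components are birational in pairs. By adjunction,
\[
K_X\equiv K_Q-3L+16L+\cO_{\PP^1}(1),
\]
where $\PP^1$ has the coordinate $h$. Hence $K_X$ is nef.

The zero locus $B$ of $\sigma$ is a smooth surface, and $\pi_1(B)=\ZZ/2$ by the Lefschetz theorem. Let $\tilde B$ be its universal cover. We compute in the Grothendieck ring of varieties, with $\LL=[\A^1]$. The parts of $X$ and $X'$ which come from $Z\sqcup\iota Z$ and $Z'\sqcup\iota Z'$ are $\PP^1$-bundles with sections over the same base, so they have the same class. For $F$ and $F'$ we use the cells of projective space. A cell $\A^i\times\A^i$ twists to a vector bundle of rank $2i$ over $B$. Two exchanged cells $\A^i\times\A^j$ and $\A^j\times\A^i$ twist to $\tilde B\times\A^{i+j}$. So $F$ and $F'$ contribute, respectively,
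\begin{gather*}
\bigl([B](1+\LL^2)+[\tilde B]\LL\bigr)(1+\LL),\\
[B](1+\LL^2+\LL^4)+[\tilde B](\LL+\LL^2+\LL^3)+[B](\LL+\LL^2).
\end{gather*}
Therefore
\begin{equation}\label{class}
[X']-[X]=[B](\LL^2-\LL^3+\LL^4)+[\tilde B]\LL^3 .
\end{equation}

For smooth projective $T$, let $t_i(T)$ be the length of the $2$-primary torsion of $H^i(T,\ZZ)$. By \cite{Bit}, the Grothendieck group is generated by smooth projective varieties, subject to the blow-up relations. The blow-up formula for integral cohomology shows that $t_8$ respects these relations. So $t_8$ extends to an additive function, and $t_8([T]\LL^j)=t_{8-2j}(T)$. The cohomology of $\tilde B$ is torsion free, while $t_2(B)=1$ and $t_0(B)=t_4(B)=0$. Now \eqref{class} gives
\[
t_8(X')-t_8(X)=-1 .
\]
So some pair of corresponding components of $X$ and $X'$ has the required property.\qed

\section{General results on loop spaces}\label{sec-general}

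We return to the notation of Section \ref{sec-main}. Only the definitions made at its beginning are used.

\subsection{Loop spaces as towers}
Fix generators $f_1,\dots,f_r$ of $\cO(U)$ which include $u_1,\dots,u_d$. Let $\cL^m(q)\subset\cL(q)$ be the closed subscheme on which all $\gamma^*f_i$ lie in $q^{-m}B[[q]]$. Let $G_n$ be the group scheme over $D$ with points $(q^nB[[q]])^d$. As a scheme it is $D\times\A^\infty$. For $q=t$, statements of the following kind are due to Drinfeld \cite{Dri}.

\begin{lem}\label{tower}
For fixed $m$ and large $n$, the group $G_n$ acts on $\cL^m(q)$ by translating $\gamma^*u$. We have $\cL^m(q)\cong Z_n\times_DG_n$, where $Z_n$ is of finite type. For a given $f\in\cO(U)$, the polar part of $\gamma^*f$ is $G_n$-invariant when $n$ is large.
\end{lem}

\begin{proof}
Let $\partial_1,\dots,\partial_d$ be the commuting derivations of $\cO(U)$ dual to the $du_i$. For $h\in G_n(B)$, put
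\[
(\gamma+h)^*f=\sum_{\nu}\gamma^*(\partial^\nu f)\,h^\nu/\nu!\ .
\]
If every $\partial_if_j$ is a polynomial of degree at most $e+1$ in the generators, then $\gamma^*(\partial^\nu f_j)$ has a pole of order at most $m(1+e|\nu|)$. So for $n>me$ the series converges and defines an action on $\cL^m(q)$. The same estimate gives the last assertion. Since $(\gamma+h)^*u=\gamma^*u+h$, we get the product decomposition, where $Z_n$ is the closed subscheme on which each $q^m\gamma^*u_i$ is a polynomial of degree less than $(m+n)\deg q$.

To see that $Z_n$ is of finite type, we may assume that $D$ is affine and $Z_n=\Spec B$. As $u$ is \'etale, we can write $\cO(U)=\CC[u,v_1,\dots,v_c]/(F_1,\dots,F_c)$, where the matrix $\partial F/\partial v$ has an inverse $I$. The universal loop makes $v$ and $I$ into a vector and a matrix over $B((q))$. Let $v_0$ and $I_0$ be the truncations of their $q$-adic expansions at a large order $\mu$. Let $B_0\subset B$ be the subalgebra generated over $\cO(D)$ by the finitely many coefficients of $u$, $v_0$ and $I_0$. The map $v_1\mapsto v_1-I_0F(u,v_1)$ is a contraction of $v+q^\mu B[[q]]^c$ with fixed point $v$. The iterates of $v_0$ have coefficients in $B_0$, and hence so does $v$. Thus $B=B_0$.
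\end{proof}

\begin{defn}\label{def-dim}
For a stable point $\xi$ of $T\times\cL^m(q)$ with image $\xi_n$ in $T\times Z_n$, we put
\[
\dim\xi=\dim\overline{\{\xi_n\}}-nd\deg q\qquad(n\gg0).
\]
\end{defn}

The subtracted number is the rank of $G_0/G_n$. So stability and dimension depend only on the ring $B[[q]]$, its topology and the translation action. They are independent of $m$, they do not change when a factor of $q$ is repeated, and they are compatible with the decomposition $B[[q_1q_2]]=B[[q_1]]\times B[[q_2]]$ for coprime $q_1$ and $q_2$.

\subsection{Loops and twisted jets}
The following is a pointwise form of the transformation rule of \cite{Y1}. We prove it with derivations, in the spirit of \cite{dFD}.

\begin{lem}\label{compare}
The stable points of $T\times Y_\infty$ correspond bijectively to those of $T\times\cL$, with the same residue fields. Moreover $\deg\xi=-\dim\xi-\ord_\xi K$.
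\end{lem}

\begin{proof}
By (T3), a stable twisted jet has its generic point in $U$. By (T2), the twisted jets with this property over an algebraically closed field $\Omega$ correspond bijectively to the loops over $\Omega$. The bijection commutes with the automorphisms of $\Omega$. Since the characteristic is zero, it identifies the points of the two spaces together with their residue fields.

Let $\xi$ be such a point, $\Omega$ an algebraic closure of $\kappa(\xi)$, and $\kappa_0$ the residue field of the image of $\xi$ in $T$. The space $\mathscr D=\Der_{\kappa_0}(\kappa(\xi),\Omega)$ is a subspace of the tangent space of either tower. It is not changed by passing to an \'etale chart. In characteristic zero, elements of a field are algebraically independent over a subfield if and only if their differentials are linearly independent. So $\xi$ is the generic point of its fiber over level $n$ if and only if $\mathscr D$ contains the tangent space of that fiber. In that case, the quotient of $\mathscr D$ by this tangent space has dimension $\trdeg_{\kappa_0}\kappa(\xi_n)$.

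The map $u$ identifies the tangent space of $\cL$ with $\Omega((t))^d$, and that of the fiber over level $n$ with $t^n\Theta_0$, where $\Theta_0=\Omega[[t]]^d$. By (T1), the tangent space of $Y_\infty$ is $\bigoplus s^{a_i}\Omega[[t]]$. The matrix $\partial u/\partial z$ identifies it with a lattice $\Theta\subset\Omega((t))^d$, and the tangent spaces of the fibers are cofinal with the $t^n\Theta$. Thus both notions of stability say that $\mathscr D$ contains a lattice. Writing $[\ :\ ]$ for relative dimension, we have in that case
\[
\dim\xi=\trdeg\kappa_0+[\mathscr D:\Theta_0],\qquad
\deg\xi=\age-\trdeg\kappa_0-[\mathscr D:\Theta].
\]
The chart of $\X$ is \'etale over $X$ in codimension one, so $\det(\partial u/\partial z)$ has order $\ord_\xi K$. Hence $[\Theta_0:\Theta]=\ord_\xi K+\sum a_i/l=\ord_\xi K+\age$, and the formula follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} D. Abramovich and A. Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. \textbf{15} (2002), 27--75.

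\bibitem{Bat} V. Batyrev, \emph{Birational Calabi--Yau $n$-folds have equal Betti numbers}, in: New trends in algebraic geometry, Cambridge Univ. Press, 1999, 1--11.

\bibitem{Bit} F. Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. \textbf{140} (2004), 1011--1032.

\bibitem{BO} A. Bondal and D. Orlov, \emph{Derived categories of coherent sheaves}, Proc. ICM Beijing 2002, Vol. II, 47--56.

\bibitem{BSV} M. S. Borman, N. Sheridan and U. Varolgunes, \emph{Quantum cohomology as a deformation of symplectic cohomology}, J. Fixed Point Theory Appl. \textbf{24} (2022).

\bibitem{Bud} N. Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

\bibitem{dFD} T. de Fernex and R. Docampo, \emph{Differentials on the arc space}, Duke Math. J. \textbf{169} (2020), 353--396.

\bibitem{Dri} V. Drinfeld, \emph{Infinite-dimensional vector bundles in algebraic geometry: an introduction}, in: The unity of mathematics, Birkh\"auser, 2006, 263--304.

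\bibitem{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. \textbf{131} (1998), 595--634.

\bibitem{KV} M. Kapranov and E. Vasserot, \emph{Vertex algebras and the formal loop space}, Publ. Math. IH\'ES \textbf{100} (2004), 209--269.

\bibitem{Kaw} Y. Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. \textbf{61} (2002), 147--171.

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{Orsay} M. Kontsevich, Lecture at Orsay, 1995.

\bibitem{KrV} A. Kresch and A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

\bibitem{LM} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem{LP} E. Lupercio and M. Poddar, \emph{The global McKay--Ruan correspondence via motivic integration}, Bull. London Math. Soc. \textbf{36} (2004), 509--515.

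\bibitem{McL} M. McLean, \emph{Birational Calabi--Yau manifolds have the same small quantum products}, Ann. of Math. \textbf{191} (2020), 439--579.

\bibitem{Rost} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. \textbf{1} (1996), 319--393.

\bibitem{SS} M. Satriano and E. Sundbo, \emph{$K$-equivalence and integral cohomology}, arXiv:2601.22085.

\bibitem{Wang} C.-L. Wang, \emph{On the topology of birational minimal models}, J. Differential Geom. \textbf{50} (1998), 129--146.

\bibitem{Y1} T. Yasuda, \emph{Twisted jets, motivic measures and orbifold cohomology}, Compos. Math. \textbf{140} (2004), 396--422. Statement numbers refer to the arXiv version.

\bibitem{Y2} T. Yasuda, \emph{Motivic integration over Deligne--Mumford stacks}, Adv. Math. \textbf{207} (2006), 707--761.

\bibitem{ZZ} N. Zhang and S. Zhang, \emph{Counterexamples to the inequality part of the DK conjecture in every dimension at least three}, arXiv:2612.01502.

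\end{thebibliography}

\end{document}
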